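\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\svskip}{\vspace{3mm}}
\newcommand{\Proof}{\noindent{\bf Proof.}\quad}
\newcommand{\QED}{\hfill Q.E.D.\par\medskip}
\newtheorem{lem}{Lemma}

\begin{document}
\title{Finite group actions on affine spaces with smooth rigid quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an involution of the complex affine four-space whose quotient is smooth
and contains no cylinder. Thus a smooth finite image of $\A^4$ need not be $\A^4$.
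Such quotients depend on arbitrarily many parameters, and similar ones exist in all higher
dimensions and for all nontrivial complex reflection groups. The fourfolds are obtained by
regluing a family of Gorenstein open log del Pezzo surfaces with an involution.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $Z$ be a smooth affine variety and let $\A^n\to Z$ be a finite surjective morphism.
If $n\le 2$, then $Z\cong\A^n$ (cf. \cite{M1}, \cite{Gu}). The same holds for every $n$ if
$Z$ is the quotient by a finite {\em linear} group, by the theorem of Chevalley, Shephard and
Todd. The projective analogue is a theorem of Lazarsfeld \cite{La}.

The aim of this article is to show that the statement fails from dimension four on, already for
double covers, and that $Z$ can be very far from an affine space. An affine variety is called
{\em rigid} if it has no nontrivial action of the additive group. A {\em cylinder} is a nonempty
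open set of the form $U\times\A^1$.

\svskip\noindent
{\bf Theorem A}\ \ {\em For every $n\ge 4$ there is an involution $\sigma$ of $\A^n$ whose fixed
locus is a coordinate hyperplane, such that $Z=\A^n/\langle\sigma\rangle$ is smooth, factorial and
rigid, and contains no cylinder. In particular, $Z\not\cong\A^n$.}

\svskip\noindent
{\bf Remark}\ \ (1) The normal finite images of $\A^2$ are determined in \cite{M2} and \cite{GS}.
In higher dimension, topological restrictions on finite images of $\A^n$ are given in \cite{Gu}
and \cite{Ku}. Topology does not distinguish our $Z$ from $\A^n$, since $Z$ is contractible
(cf. \cite{KPR}). {\em We do not settle the remaining case $n=3$.}

\svskip\noindent
(2) Non-linearizable actions of some non-abelian finite groups on complex affine spaces are
constructed in \cite{MP} and \cite{FM}, following \cite{Sc}. The recent counterexample
$W\times\A^1\cong\A^5$ to the cancellation problem (\cite{OAI}; see also \cite{ADWW}) gives a
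non-linearizable involution of $\A^5$, but its quotient is again $\A^5$. We do not use these examples.

\svskip\noindent
(3) The starting point is one surface in the classification of Miyanishi and Zhang \cite{MZ}.
For $h\ne 0$, the closure of $uv=z^4+h$ in $\BP(2,2,1,1)$ is a Gorenstein log del Pezzo surface of
degree $4$ with two nodes on the boundary. With the involution $u\leftrightarrow v$, it is the
surface of Figure 36 in \cite{MZ}. The affine surface has many additive group actions, and none of
them is compatible with the involution. We reglue a family of these surfaces along some divisors
of the base. The additive group actions undo the regluing upstairs, but they are not available
on the quotient.

\svskip\noindent
(4) Several ingredients are borrowed. Gluing of generic and local data is a basic tool of Kraft and
Schwarz \cite{KS}. Families of $\A^1$-ruled surfaces whose rulings do not globalize are studied in
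\cite{GMM} and \cite{DK}. The passage to the leading part of a locally nilpotent derivation is due
to Makar-Limanov \cite{ML}.

\svskip
The construction works under the following assumption.

\svskip\noindent
{\bf Hypothesis (H)}\ \ {\em $G$ is a finite group acting faithfully and linearly on a vector space
$V$ of dimension $\ell$, $p$ is a prime number, and $\chi:G\to\mu_p$ is a surjective character.}

\svskip\noindent
{\bf Theorem B}\ \ {\em Under the Hypothesis (H), put $n=\ell+p+1$. There is a faithful action of $G$
on $X=\A^n$ with the following properties.
\begin{enumerate}
\item[{\rm (1)}] The quotient $Z=X/G$ is rigid, and the action is not linearizable.
\item[{\rm (2)}] If $G$ is generated by pseudo-reflections of $V$, then $Z$ is smooth and factorial,
and contains no cylinder.
\end{enumerate}}

Every nontrivial complex reflection group satisfies (H), with $\chi$ a power of the determinant.
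Hence each of them acts on some affine space with a smooth quotient which is not an affine space.
For a real reflection group of rank $\ell$, one can take $n=\ell+3$.

The action depends on a finite set $\Sigma\subset\C^*$ with at least two elements, whose $p$-th
powers are pairwise distinct. We write $Z_\Sigma$ for the fourfold obtained from $G=\Z/(2)$ and $\ell=1$.

\svskip\noindent
{\bf Theorem C}\ \ {\em If $Z_\Sigma\cong Z_{\wt\Sigma}$, then
$\wt\Sigma\cup(-\wt\Sigma)=\lambda(\Sigma\cup(-\Sigma))$ for some $\lambda\in\C^*$. Hence the smooth
fourfolds doubly covered by $\A^4$ depend on arbitrarily many parameters.}

\svskip
The ground field is $\C$. We abbreviate ``locally nilpotent derivation'' to LND, and we use the
following standard facts about a nonzero LND $D$ of a domain $Y$ containing $\C$
(cf. \cite[Chapter 1]{Fr}). The ring $\Ker D$ is factorially closed and algebraically closed in $Y$.
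The localization of $Y$ at the nonzero elements of $\Ker D$ is a polynomial ring $L[\tau]$, where
$L=\Frac(\Ker D)$ and $D=d/d\tau$. In particular, $Df\in fY$ implies $Df=0$.

\section{Construction of the $G$-variety $X$}

We assume the Hypothesis (H). Put $H=\Ker\chi$. Fix $\sigma\in G\setminus H$ and put $\zeta=\chi(\sigma)$.
Choose a nonzero $w\in\C[V]$ with $g(w)=\chi(g)w$ for all $g\in G$, and such that
\[
\mbox{$w^p$ is divisible in $\C[V]^G$ by $\ell$ algebraically independent elements.} \tag{$*$}
\]
A nonzero semi-invariant with character $\chi$ exists because the action is faithful, and ($*$) holds
after multiplying it by $\ell$ algebraically independent invariants. When $G=\Z/(2)$ and $\ell=1$,
we take $w$ to be the coordinate on $V$.

Let $P=\C[V][a_0,\dots,a_{p-1},z]$, a polynomial ring in $n$ variables. We let $G$ fix $z$ and the $a_j$. Set
\[
u_i=\sum_{j=0}^{p-1}(\zeta^iw)^ja_j\quad(i\in\Z/(p)),\qquad
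h=u_0u_1\cdots u_{p-1}-z^4,\qquad t=wh.
\]
These elements are fixed by $H$, and $\sigma(u_i)=u_{i+1}$, $\sigma(h)=h$, $\sigma(t)=\zeta t$.
Put $A=\C[V][h]$ and $K=\Frac A$. Since $pw^ja_j=\sum_i\zeta^{-ij}u_i$, we have
\[
R:=P\otimes_AK=K[u_0,\dots,u_{p-1},z]/(u_0\cdots u_{p-1}-z^4-h).
\]
Put $M=u_1\cdots u_{p-1}$. Define a $K$-linear LND $\partial$ of $R$ by
\[
\partial z=M,\qquad \partial u_0=4z^3,\qquad \partial u_i=0\quad(i\ne 0).
\]
Then $D_0=w^{p-1}\partial$ maps $P$ into itself and commutes with $H$. The same is true of
$D_i=\sigma^iD_0\sigma^{-i}$.

With $\Sigma$ as in the introduction, put
\[
q_0=\prod_{c\in\Sigma}(t-c),\qquad q_i=\sigma^i(q_0),\qquad q=q_0\cdots q_{p-1},\qquad r_i=q/q_i.
\]
The $q_i$ are pairwise coprime in $\C[t]$, and $q$ is a $G$-invariant polynomial which does not vanish at
$t=0$. The $K$-automorphism $e_i=\exp(-D_i/q_i)$ of $R$ preserves $P[1/q]$. We define
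\[
P_i=P[1/r_i],\qquad B_i=e_i(P_i),\qquad B=\bigcap_iB_i .
\]
Each $B_i$ is $H$-stable and $\sigma(B_i)=B_{i+1}$. So $G$ acts on $X=\Spec B$, and the action is
faithful because $A\subset B$. We put $Z=X/G=\Spec B^G$.

\begin{lem}
There is a $K$-automorphism $\gamma$ of $R$, commuting with $H$, such that $\gamma(P)=B$ and
$\gamma(P_i)=B_i$ for all $i$. In particular, $X\cong\A^n$, $B[1/r_i]=B_i$ and $B[1/q]=P[1/q]$.
\end{lem}

\Proof
The ring $B_i$ is finitely generated, and $B_i[1/q_i]=P[1/q]$ is stable under every $D_j$. Hence
there is an $N$ such that $q_i^ND_j(B_i)\subset B_i$ for all $i,j$. Choose $\rho_j\in\C[t]$ with
\[
\rho_j\equiv 1\pmod{q_j},\qquad \rho_j\equiv 0\pmod{r_j^N},
\]
and put $\varepsilon_j=\exp(-\rho_jD_j/q_j)$.

The automorphism $e_j^{-1}\varepsilon_j=\exp(-(\rho_j-1)D_j/q_j)$ preserves $P_j$, whence
$\varepsilon_j(P_j)=B_j$. If $i\ne j$, then $q_j$ is a unit in $P_i$ and in $B_i$, and $q_i^N$ divides
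$\rho_j$. Thus $\rho_jD_j/q_j$ is an LND of both rings, and $\varepsilon_j$ preserves both. Therefore
$\gamma=\varepsilon_{p-1}\cdots\varepsilon_0$ maps $P_i$ onto $B_i$ for every $i$. The $r_i$ generate the
unit ideal of $\C[t]$, so $P=\bigcap P_i$ and $\gamma(P)=B$.
\QED

By Lemma 1, the open set $\{q\ne0\}$ of $X$ is equivariantly isomorphic to an open set of the
representation $V\times\A^{p+1}$. It contains the origin $o$, which is a fixed point of $G$.

\begin{lem}
Suppose that $G$ is generated by pseudo-reflections of $V$. Then:
\begin{enumerate}
\item[{\rm (1)}] $Z$ is smooth and factorial.
\item[{\rm (2)}] If $Z$ is rigid, then it contains no cylinder.
\end{enumerate}
\end{lem}

\Proof
(1) The variety $\Spec P^G$ is an affine space by the theorem of Chevalley, Shephard and Todd.
So $Z$ is smooth where $q\ne 0$. The ring $B^H[1/t]$ is obtained from $B^G[1/t^p]$ by adjoining a
$p$-th root of the unit $t^p$, so this extension is finite and \'etale. The same holds for $P$.
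Since $\gamma$ identifies $P^H[1/t]$ with $B^H[1/t]$, the variety $Z$ is also smooth where $t^p\ne0$.
These two open sets cover $Z$.

The pull-back to $X$ of a prime divisor $E$ of $Z$ is the divisor of a semi-invariant $f\in B$.
Dividing $f$ by a local equation of $E$ at the image of $o$, we get a semi-invariant which is a
unit at the fixed point $o$. So the character of $f$ is trivial, and $E$ is the divisor of $f\in B^G$.

\svskip\noindent
(2) Let $U\times\A^1$ be a cylinder in $Z$, with coordinate $\tau$ on $\A^1$. We may assume $U$ affine.
The complement of the cylinder is then the zero set of some $f\in B^G$, by (1). As a unit on the cylinder,
$f$ does not depend on $\tau$. Hence $f^Nd/d\tau$ is a nonzero LND of $B^G$ for $N$ large.
\QED

We give $R$ the degree function with
\[
\deg u_i=4,\qquad \deg z=p,\qquad \deg\lambda=0\quad(\lambda\in K^*).
\]
It is $G$-invariant, and its associated graded ring is the domain
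\[
\ol R=K[u_0,\dots,u_{p-1},z]/(u_0\cdots u_{p-1}-z^4).
\]
We write $\ol f\in\ol R$ for the leading form of $f\in R$. For a subring $C\subset R$, we write
$\gr C$ for the graded subring of $\ol R$ spanned by the leading forms of the elements of $C$. Put
\[
Y=\gr(B^G).
\]
Averaging over $G$ shows that $Y=(\gr B)^G$, so $\gr B$ is integral over $Y$. The rings $R$ and $\ol R$ are the
localizations of $B$ and $\gr B$ at $A^G\setminus\{0\}$. Since $G$ acts faithfully on $K$, Galois descent gives
\[
R=R^G\otimes_{K^G}K,\qquad \ol R=\ol R^G\otimes_{K^G}K=Y\otimes_{A^G}K. \tag{1}
\]
In particular, $Y$ has transcendence degree $n$ over $\C$.

The next lemma describes the effect of the regluing on the graded ring.

\begin{lem}
Fix $c\in\Sigma$. Let $A'$ and $B'$ be obtained from $A$ and $B$ by inverting $w$ and $q/(t-c)$, and put
$\pi=q_0/w^{p-1}$. Then $\gr B'$ contains, and is integral over, the ring
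\[
\Lambda=A'\,[\,\pi^4u_0,\ M^3/\pi^4,\ u_2-u_1,\dots,u_{p-1}-u_1\,],
\]
which is a polynomial ring in $p$ variables over $A'$. {\em (The differences are absent if $p=2$.)}
\end{lem}

\Proof
We have $e_0=\exp(-\partial/\pi)$. By Lemma 1, $B'=A'[u_0',u_1,\dots,u_{p-1},z']$, where
\[
z'=z-\frac M\pi,\qquad
u_0'=u_0-\frac{4z^3}{\pi}+\frac{6z^2M}{\pi^2}-\frac{4zM^2}{\pi^3}+\frac{M^3}{\pi^4}.
\]
These elements satisfy
\begin{align}
z'^4&=u_0'M-h, \tag{2}\\
\pi^4u_0&=\pi^4u_0'+4\pi^3z'^3+6\pi^2z'^2M+4\pi z'M^2+M^3. \tag{3}
\end{align}
So $B'$ contains $C=A'[\pi^4u_0,\,u_0',\,u_2-u_1,\dots,u_{p-1}-u_1]$. Since $\deg M=4(p-1)>\deg z$, the
leading form of $u_0'$ is $M^3/\pi^4$. The leading forms of the $p$ generators of $C$ are algebraically
independent over $K$. Hence $C$ is a polynomial ring over $A'$, and $\gr C=\Lambda$.

We first show that $B'=C[u_1,z']$ is finite over $C$. The element $M$ is a monic polynomial of degree $p-1$ in
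$u_1$ with coefficients in $C$. Give the weights $0$, $2$ and $p-1$ to $C$, $u_1$ and $z'$. Then (2) and (3)
express $z'^4$ and $u_1^{3(p-1)}$ as $C$-linear combinations of monomials in $u_1,z'$ of smaller weight.
By induction on the weight, $B'$ is spanned over $C$ by the $u_1^iz'^j$ with $i<3(p-1)$ and $j<4$.

Next, $\ol R$ is free over $\Lambda\otimes_{A'}K$, with basis the monomials $u_1^iz^j$ for $i<3(p-1)$
and $j<4$. Call them $b_1,\dots,b_m$. Then they form a basis of $R$ over $C\otimes_{A'}K$, and
$\deg\sum c_kb_k=\max_k\deg(c_kb_k)$ for $c_k\in C\otimes_{A'}K$.

Now let $0\ne f\in B'$. The $(k,l)$-entry of the matrix of multiplication by $f$ has degree at most
$\deg f+\deg b_l-\deg b_k$. So the characteristic polynomial gives a relation
\[
f^m+c_1f^{m-1}+\cdots+c_m=0,\qquad \deg c_k\le k\deg f.
\]
Here $c_k\in C$, because $f$ is integral over the normal ring $C$. The part of degree $m\deg f$ of this
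relation is an integral equation for $\ol f$ over $\Lambda$.
\QED

\section{Additive group actions and isomorphisms of the quotient $Z$}

We begin with the directions along the fibres of $X\to\Spec A$.

\begin{lem}
\begin{enumerate}
\item[{\rm (1)}] Let $p=2$, and let $\Omega$ be an algebraically closed field containing $K$. Let
$F\in\ol R\otimes_K\Omega$ be homogeneous of positive degree. Suppose that $F$ takes a nonzero constant value
on a nonconstant solution of $u_0u_1=z^4$ in $\Omega[\tau]$. Then $F$ is a scalar multiple of a power of
$u_0$ or of $u_1$.
\item[{\rm (2)}] For any $p$, no nonzero homogeneous $K$-linear LND of $\ol R$ commutes with $\sigma$.
\end{enumerate}
\end{lem}

\Proof
(1) The polynomials $u_0(\tau)$ and $u_1(\tau)$ have no common zero, for $F$ would vanish there. Neither of them
is zero, since the solution is nonconstant. Hence $u_0=\alpha^4$, $u_1=\beta^4$ and $z=\alpha\beta$ for some
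$\alpha,\beta\in\Omega[\tau]$, not both constant. Every linear factor of the binary form $F(x^4,y^4,xy)$ is
constant on $(\alpha,\beta)$. So all these factors are proportional. The form is invariant under
$(x,y)\mapsto(\sqrt{-1}\,x,-\sqrt{-1}\,y)$, and therefore it is a scalar multiple of a power of $x$ or of $y$.

\svskip\noindent
(2) Suppose that $D$ is such a derivation. If $D$ kills one $u_i$, then it kills all of them and $D=0$.
So $Du_i\ne0$ for all $i$. Also $Dz\ne0$, because $\Ker D$ is factorially closed.

Let $p=2$. The graded ring $\Ker D$ has transcendence degree one over $K$, so it contains a nonzero homogeneous
element $F$ of positive degree. Apply (1) to the inclusion $\ol R\subset L[\tau]$, with $\Omega$ an algebraic
closure of $L$. We find that $D$ kills $u_0$ or $u_1$, a contradiction.

Let $p$ be odd, and let $e$ be the degree of $D$. Since $z$ does not divide $Dz$, we have $p+e\equiv0\pmod 4$.
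Then $\deg Du_i\equiv 3p\pmod 4$, so $z^3$ divides $Du_i$. Hence $\deg_\tau u_i>3\deg_\tau z$ for all $i$.
This contradicts $\sum_i\deg_\tau u_i=4\deg_\tau z$.
\QED

The regluing excludes the other directions.

\begin{lem}
Let $Y^*\supset Y$ be a domain which is integral over $Y$. Then every LND of $Y^*$ kills $A^G$.
\end{lem}

\Proof
Let $D\ne0$ be an LND of $Y^*$, so that $Y^*\subset L[\tau]$. Suppose that $T=t^p$ is not killed by $D$.
Then $T$ is a polynomial in $\tau$ of some degree $m>0$. We claim that, for $c\in\Sigma$, every irreducible
factor of $T-c^p$ in $L[\tau]$ has multiplicity divisible by $3$.

Let $\nu$ be the $\Z$-valued valuation defined by such a factor. Its residue field has transcendence degree
$n-1$. Since $L[\tau]$ is a localization of $Y^*$, and $Y^*$ is integral over $Y$, the quotient of $Y$ by the
centre of $\nu$ also has transcendence degree $n-1$.

Restrict $\nu$ to $\Frac Y$ and extend it to a $\Q$-valued valuation $\nu'$ of $\Frac\ol R$. Then $\nu'\ge0$ on
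$\gr B$. After composing $\nu'$ with a power of $\sigma$, we may assume that $\nu'(t-c)>0$. Then $t=wh$ and
$q/(t-c)$ have value zero, and so does $w$. In the notation of Lemma 3, it follows that $\nu'\ge0$ on $\gr B'$ and
\[
\nu'(\pi)=\nu'(t-c)=\nu(T-c^p).
\]
By Lemma 3, the quotient of $\Lambda$ by the centre of $\nu'$ has transcendence degree at least $n-1$. This centre
contains $t-c=wh-c$, which is a prime element of the $n$-dimensional affine domain $\Lambda$. So the centre is
generated by $t-c$, and it does not contain the variable $M^3/\pi^4$. Thus
\[
3\nu'(M)=4\nu'(\pi).
\]
Now $M$ lies in $(\Frac\ol R)^H=(\Frac Y)(t)$. This extension of $\Frac Y$ is unramified at $\nu$, because $t^p$
is a unit there. Hence $\nu'(M)\in\Z$, and the claim follows.

By the claim, $dT/d\tau$ has at least $2m/3$ zeros, counted with multiplicity, among the roots of each $T-c^p$.
There are at least two distinct values $c^p$, so $4m/3\le m-1$. This is impossible.

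Therefore $D$ kills $T=w^ph^p$. By ($*$) and factorial closedness, $D$ kills $h$ and $\ell$ algebraically
independent elements of $\C[V]^G$. So it kills $A^G$.
\QED

\begin{lem}
\begin{enumerate}
\item[{\rm (1)}] For every $\C$-derivation $D$ of $B^G$, the numbers $\deg Df-\deg f$ are bounded above.
\item[{\rm (2)}] $Z$ is rigid.
\end{enumerate}
\end{lem}

\Proof
(1) The derivation $D$ extends to $R^G$ by localization, and then to $R$ because $K/K^G$ is separable. If
$\lambda\in K$, then $D\lambda$ is a $K$-linear combination of the values of $D$ on $h$ and on the coordinates
of $V$. So $\deg D\lambda$ is bounded independently of $\lambda$. Every $f\in R$ is a $K$-linear combination of
monomials in $z$ and the $u_i$ of degree at most $\deg f$. The assertion now follows from the Leibniz rule.

\svskip\noindent
(2) Let $D$ be a nonzero LND of $B^G$, and let $e$ be the maximum of $\deg Df-\deg f$. Then $D$ induces a nonzero
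homogeneous LND $\ol D$ of degree $e$ on $Y$. By Lemma 5, $\ol D$ is $A^G$-linear. By the identity (1), it extends
to a homogeneous $K$-linear LND of $\ol R$ which commutes with $G$. This contradicts Lemma 4 (2).
\QED

In the next three lemmas we take $G=\Z/(2)$ and $\ell=1$. Put $y=w^2$, so that $A=\C[w,h]$ and $A^G=\C[y,h]$.
The involution acts trivially on $B/wB=P/wP$, whence $B=B^G\oplus B^Gw$. The ring $P$ is a free $A$-module with a basis
containing $1$, since $h$ is monic in $a_0$. By Lemma 1 the same holds for $B$, and so $B\cap K=A$.

Suppose that $Z_\Sigma\cong Z_{\wt\Sigma}$. We mark the objects attached to $\wt\Sigma$ with a tilde, and we identify
$\wt B^G$ with $B^G$. Degrees and leading forms refer to the structure attached to $\Sigma$.

\begin{lem}
We have $\wt A^G=A^G$.
\end{lem}

\Proof
By Lemma 1, the ring $\wt B=B^G\oplus B^G\wt w$ has a nonzero LND $D$ which kills $\wt w$ and $\wt h$.
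Filter $\wt B$ by
\[
\deg(f_0+f_1\wt w)=\max\{\deg f_0,\ \deg f_1+\tfrac12\deg\wt y\}.
\]
The associated graded ring is $Y[W]/(W^2-\ol{\wt y})$. It is reduced, and its minimal primes meet $Y$ in zero.
On $B^G$ we can write $D=D'+\wt wD''$ with derivations $D',D''$ of $B^G$. So $D$ has finite degree by Lemma 6 (1),
and it induces a nonzero LND on the graded ring. In characteristic zero a derivation preserves every minimal prime.
Hence we obtain a nonzero LND $\ol D$ of a domain $Y^*$ which contains $Y$ and is integral over it.

Let $F\in Y$ be the leading form of $\wt y$ or of $\wt h$. Then $\ol DF=0$. By Lemma 5, we have $K^G\subset L$ and
$\ol R^G\subset L[\tau]$, where $L=\Frac(\Ker\ol D)$. Embed $K$ over $K^G$ in an algebraic closure $\Omega$ of $L$.
By the identity (1), we get a $K$-algebra homomorphism $\ol R\to\Omega[\tau]$, which sends $F$ to a nonzero constant.
Its image is not contained in $\Omega$, because $\ol D$ does not vanish on $Y$.

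If $\deg F>0$, then $F$ is a multiple of a power of $u_0$ or of $u_1$ by Lemma 4 (1). This is impossible, as $F$ is
$G$-invariant. So $\wt y$ and $\wt h$ lie in $B^G\cap K=A^G$. The opposite inclusion follows by symmetry.
\QED

\begin{lem}
We may identify $\wt B$ with $B$ so that $\wt A=A$, $\wt w\in\C^*w$ and
$\{K\wt u_0,K\wt u_1\}=\{Ku_0,Ku_1\}$.
\end{lem}

\Proof
By Lemma 7, $\wt K^G=K^G$ and $\wt R^G=R^G$. Embed $K$ and $\wt K$ in an algebraic closure $\Omega$ of $K^G$.
The ring $R_\Omega=R^G\otimes_{K^G}\Omega$ has the two presentations $u_0u_1=z^4+h$ and
$\wt u_0\wt u_1=\wt z^4+\wt h$ over $\Omega$.

Each $\wt u_i$ is killed by a nonzero $\Omega$-linear LND of $R_\Omega$. Passing to the leading part of this
derivation and using Lemma 4 (1), we see that the leading form of $\wt u_i$ is a multiple of a power of $u_0$ or of
$u_1$. The product of these two leading forms is the leading form of $\wt z^4\in R^G$, so it is $G$-invariant.
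Hence, up to scalars and the order of the first two, the leading forms of $\wt u_0,\wt u_1,\wt z$ are
$u_0^k,u_1^k,z^k$ for some $k\ge1$.

The monomials $\wt z^j$, $\wt u_0^i\wt z^j$, $\wt u_1^i\wt z^j$ $(i\ge1,\ j\ge0)$ form a basis of $R_\Omega$, and their
leading forms are linearly independent. So the degree of every nonzero element of $R_\Omega$ is divisible by $2k$.
Since $\deg z=2$, we get $k=1$. Thus, up to order,
\[
\wt z\in\Omega[z],\qquad \wt u_i=\lambda_iu_i+g_i(z),\qquad \lambda_i\in\Omega^*.
\]
The product $\wt u_0\wt u_1$ lies in $\Omega[z]$, which forces $g_0=g_1=0$.

An element of ${\rm Gal}(\Omega/K^G)$ preserves the line $\Omega u_0$ if and only if it fixes $K$, and otherwise it exchanges
$\Omega u_0$ and $\Omega u_1$. The same holds with tildes, so $\wt K=K$. Then $\wt y/y$ is a square in $K^G$.
Both $y$ and $\wt y$ are prime in $A^G$, whence $\wt y\in\C^*y$. It follows that
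$\wt B=B^G[\wt w]=B$ and $\wt A=A$. Finally $\wt u_i\in R$, so $\lambda_i\in K$.
\QED

\begin{lem}
We have $\wt\Sigma\cup(-\wt\Sigma)=\lambda(\Sigma\cup(-\Sigma))$ for some $\lambda\in\C^*$.
\end{lem}

\Proof
Let $f$ be a prime element of $A$ which does not divide $w$, and put $k_f=\Frac(A/fA)$. The ring $P/fP$ embeds in the
domain $k_f[u_0,u_1,z]/(u_0u_1-z^4-h)$. So $f$ is prime in $P$, and also in $B$ by Lemma 1. Multiply $u_0$ and $u_1$
by elements of $K^*$ so that they become units of the local ring $B_{fB}$. Call $f$ {\em special} if their
residues are algebraically dependent over $k_f$. This notion depends only on $A$, $B$ and the pair of lines
$Ku_0,Ku_1$. By Lemma 8, it is the same for $\Sigma$ and for $\wt\Sigma$.

If $f$ does not divide $q$, then $B_{fB}=P_{fP}$ and $f$ is not special. If $f=t-c$ with $c\in\Sigma$, then $u_1$ is a
unit of $B_{fB}$, and $\pi^4u_0\equiv u_1^3\pmod f$ by (3). So $t-c$ is special, and so is $t+c$ by applying $\sigma$.

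Thus the elements $t\pm c$ and the elements $\wt t\pm\wt c$ agree up to constant factors. In particular
$\wt t=\lambda t+\mu$ with constants $\lambda\ne0$ and $\mu$. Both $t$ and $\wt t$ vanish on $w=0$, so $\mu=0$.
The lemma follows.
\QED

\svskip\noindent
We can now deduce Theorem B. We have $X\cong\A^n$ by Lemma 1, and $Z$ is rigid by Lemma 6. If the action were
linearizable, then $X$ would be equivariantly isomorphic to its tangent representation $V\times\A^{p+1}$ at $o$.
The quotient of that representation is $(V/G)\times\A^{p+1}$, which is not rigid. This gives the assertion (1),
and the assertion (2) follows from Lemma 2.

\svskip\noindent
For Theorem A, let $G=\langle\sigma\rangle\cong\Z/(2)$ act on $V=\C^{n-3}$ by changing the sign of the first
coordinate $x_1$, and apply Theorem B with $p=2$. Since $\gamma$ fixes $x_1$, this function is a coordinate of $X\cong\A^n$.
Every fixed point of $\sigma$ lies on the hyperplane $x_1=0$. On this hyperplane $w$ and $t$ vanish, so it is contained in
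the open set $\{q\ne0\}$, where $\sigma$ is the linear reflection. Hence the fixed locus is exactly this hyperplane.

\svskip\noindent
Theorem C is Lemma 9. The sets $\Sigma$ with $m$ elements give $m-1$ independent parameters.

\end{document}
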